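\documentclass{amsart}
\numberwithin{equation}{section}
\usepackage[letterpaper,top=2cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem,booktabs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\kz}{\mathfrak f}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cE}{\mathcal E}
\newcommand{\cU}{\mathcal U}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\step}[1]{\par\smallskip\noindent\underline{#1}\par}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title[Instability of the Kolmogorov--Zakharov Spectrum]{Instability of the Kolmogorov--Zakharov Spectrum in Weighted $L^\infty$ for the Wave Kinetic Equation without Isotropy}
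\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Kolmogorov--Zakharov inverse cascade $|p|^{-7/3}$ for the kinetic equation of the three-dimensional cubic Schr\"odinger equation. This spectrum is known to be globally stable under isotropic perturbations. We prove that it is nonlinearly unstable without isotropy, even modulo translations and changes of amplitude. There is a fixed weighted $L^\infty$ neighborhood of the spectrum such that, for a generic smooth perturbation however small, no solution stays in that neighborhood for any positive time. The obstruction comes from the first spherical harmonic, whose Mellin symbol has winding number $-1$. The higher harmonics are controlled through a gain-loss cancellation. The proof uses no computer assistance.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Introduction of the Problem}
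\ \par
The central prediction of wave turbulence is that weakly interacting waves carry their conserved quantities across scales along power laws, the Kolmogorov--Zakharov (KZ) spectra \cite{ZLF}. For the cubic Schr\"odinger equation in dimension three, the spectrum that carries mass toward low frequencies is $|p|^{-7/3}$ \cite{DNPZ}. It is an exact steady state of the wave kinetic equation, which has been rigorously derived by Deng and Hani \cite{DH}. The spectrum is isotropic, but its perturbations need not be. Its universality therefore depends on its stability under general perturbations.

A linear theory for this question was built by Balk and Zakharov \cite{BZ}. They attach a Mellin symbol to each angular harmonic and read off stability from its winding number. For $|p|^{-7/3}$, the isotropic problem is by now well understood. Escobedo, Mischler, and Vel\'azquez solved the linearized equation \cite{EMV1}, and constructed local solutions of the Uehling--Uhlenbeck equation with this singularity \cite{EMV2}. Collot, Dietert, and Germain proved nonlinear stability in the stationary setting \cite{CDG}. Costa, Krstulovic, and Nazarenko compared the linear theory with simulations \cite{CKN}. The strongest result is due to Wang, who recently proved global nonlinear stability for the evolution problem \cite{Wang}. All of these works on $|p|^{-7/3}$ assume isotropy. To our knowledge, it was not known whether the spectrum is stable without that assumption, or even whether the equation can be solved near it.

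Without isotropy, a local theory for bounded data was developed by Germain, Ionescu, and Tran \cite{GIT}. Zhu \cite{Zhu} then studied the sharp decay thresholds in weighted $L^\infty$ for power-law dispersions. We borrow two ideas from \cite{Zhu}. The first is to keep the gain and loss terms together when two frequencies are high and two are low. The second is to treat inputs with no regularity in $L^2(\mathbb S^2)$, where the Funk--Hecke formula turns averages over resonant circles into Legendre polynomials. No theorem of \cite{Zhu} is used.

In this paper we use these ideas to settle the stability problem without isotropy in weighted $L^\infty$. The answer is negative.

\subsection{The Model}
\ \par
With a convenient unit of time, the equation is $\partial_tf=\mathcal C[f]$, where
\begin{equation}\label{wke}
\begin{aligned}
\mathcal C[f](p_0)\triangleq\frac1{\pi^2}\iiint_{\R^9}&\big[(f_0+f_1)f_2f_3-f_0f_1(f_2+f_3)\big]\\
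&\times\delta(p_0+p_1-p_2-p_3)\,\delta(\omega_0+\omega_1-\omega_2-\omega_3)\,dp_1dp_2dp_3,
\end{aligned}
\end{equation}
$f_j=f(p_j)$ and $\omega_j=|p_j|^2$. A \emph{solution} on $[0,T]$ with datum $f^{\rm in}$ is a Borel function such that, for almost every $p$,
\begin{equation}\label{sol}
f(t,p)=f^{\rm in}(p)+\int_0^t\mathcal C[f(t')](p)\,dt'\qquad\mbox{for all }t\in[0,T].
\end{equation}
We set
$$n(\omega)\triangleq\omega^{-7/6},\qquad \kz(p)\triangleq n(|p|^2)=|p|^{-7/3}.$$
The integral $\mathcal C[\kz](p)$ converges absolutely and vanishes for $p\ne0$; see Lemma \ref{nonlin}. As in \cite{CDG,Wang}, mass that reaches the singular point leaves the system.

The equation is invariant under translations in $p$, so every $A\,\kz(\cdot-q)$ is also a steady state. We measure the distance to this family. For $0<\delta<1/2$, let
$$\cU_\delta\triangleq\left\{f:\ \left\|\frac{f}{A\,\kz(\cdot-q)}-1\right\|_{L^\infty}\le\delta\ \mbox{ for some }A\in[\tfrac12,2],\ q\in\R^3\right\}.$$
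Let $\mathcal D$ be the Fr\'echet space of real $C^\infty$ functions that are supported in $\{|p|\le1\}$ and vanish to infinite order at the origin.

\subsection{Main Results}
\ \par
A short form of our result is the following.

\begin{theorem}\label{main}
There is $\delta>0$ with the following property. For every $h^{\rm in}$ outside a meagre subset of $\mathcal D$ and every $T>0$, no solution on $[0,T]$ with datum $\kz(1+h^{\rm in})$ takes all its values in $\cU_\delta$.
\end{theorem}

By Baire's theorem such $h^{\rm in}$ are dense in $\mathcal D$, so they can be arbitrarily small. Theorem \ref{full} is the complete statement. It also provides a fixed unstable profile, and a version with a finite inertial range.

\begin{remark}
If $h^{\rm in}\in\mathcal D$ is radial and small, then by \cite{Wang} there is a solution that stays in $\cU_\delta$ for all time. Theorem \ref{main} shows that this fails without isotropy, even locally in time. In particular, for generic data there is no solution with $f/\kz\in C([0,T];L^\infty)$.
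\end{remark}

\begin{remark}
Here is a heuristic explanation, which is not used in the proof. The linearized flow turns a dipolar perturbation into the mode $h=e\cdot p/|p|^2$, a drift solution in the sense of Kats and Kontorovich \cite{KK}. This mode generates translations, so one might expect the singular point simply to move. However, the collision time at distance $r$ from that point is $r^{2/3}$. The spectrum at that scale can therefore follow only at speed $r^{1/3}$, which tends to zero with $r$.
\end{remark}

\begin{remark}
We do not describe the dynamics outside $\cU_\delta$. We also do not decide stability under even perturbations, for which the first harmonic is absent.
\end{remark}

\subsubsection{First Reduction}
\ \par
Write $p_j=r_j\sigma_j$ with $\sigma_j\in\mathbb S^2$, and set
$$(\epsilon_0,\epsilon_1,\epsilon_2,\epsilon_3)\triangleq(1,1,-1,-1),\quad n_j\triangleq n(\omega_j),\quad x_j\triangleq\omega_j^{7/6},\quad\mu\triangleq\min_j\omega_j,\quad\Delta\triangleq\sum_j\epsilon_jx_j.$$
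For fixed $\omega_j>0$ with $\sum\epsilon_j\omega_j=0$, normalize $\delta(\sum\epsilon_jr_j\sigma_j)\,d\sigma_0\cdots d\sigma_3$ to a probability measure, with expectation $\E$. By Lemma \ref{angles}, the substitution $f=\kz(1+h)$ gives
\begin{equation}\label{heq}
\omega^{1/3}\partial_th=\cQ(h),
\end{equation}
where, in the variables $\omega=|p|^2$ and $\sigma=p/|p|$,
$$\cQ(h)(\omega,\sigma)\triangleq\iint_{\omega_0=1}\sqrt\mu\,n_1n_2n_3\,\E\Big[\sum_k\epsilon_kx_k\prod_{j\ne k}\big(1+h(\omega\omega_j,\sigma_j)\big)\,\Big|\,\sigma_0=\sigma\Big]d\omega_2d\omega_3.$$
Let $\cL$ be the linear part of $\cQ$, and let $\Pi^l_{ij}\triangleq\E P_l(\sigma_i\cdot\sigma_j)$, where $P_l$ is the Legendre polynomial. If $Y$ is a spherical harmonic of degree $l$, then rotation invariance and the Funk--Hecke formula give $\E[Y(\sigma_j)|\sigma_i]=\Pi^l_{ij}Y(\sigma_i)$. Hence $\cL(\omega^{-z}Y)=W_l(z)\omega^{-z}Y$, where
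\begin{equation}\label{W}
W_l(z)\triangleq\iint_{\omega_0=1}\sqrt\mu\,n_1n_2n_3\sum_j(\Delta-\epsilon_jx_j)\,\omega_j^{-z}\,\Pi^l_{0j}\,d\omega_2d\omega_3.
\end{equation}
Introduce the set of ordered configurations and its measure,
$$\cS\triangleq\{0<\mu=\omega_1<\omega_2<\omega_3<\omega_0=1,\ \omega_2+\omega_3=1+\mu\},\qquad dm\triangleq\mu^{-2/3}n_2n_3\,d\mu\,d\omega_2.$$
The Zakharov transformation (Lemma \ref{fold}) rewrites \eqref{W} as
\begin{equation}\label{F}
W_l(z)=2\int_\cS F_l(z)\,dm,\qquad F_l(z)\triangleq\sum_{i,j}\epsilon_i(\Delta-\epsilon_jx_j)\Big(\frac{\omega_i}{\omega_j}\Big)^z\Pi^l_{ij}.
\end{equation}
The terms $i=j$ contribute $-\nu$, where $\nu\triangleq2\int_\cS\sum_jx_j\,dm>0$. If $W_l$ has no zero on $\Re z=s$, we denote by $\kappa_l(s)$ the winding number of $W_l(s+i\tau)$ about $0$, as $\tau$ runs from $-\infty$ to $+\infty$.

\subsubsection{Outline of the Proof}
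\ \par
The main task is to show that, for a small $s>0$, we have $\kappa_l(s)\le0$ for all $l$ and $\kappa_1(s)=-1$. Table \ref{tab} lists the three arguments.

\begin{table}[htbp]
\centering
\caption{Overview of the harmonics}\label{tab}
\begin{tabular}{cccl}
\toprule
Degree & Line studied & $\kappa_l(s)$ & Mechanism\\
\midrule
$l=1$ & $\Re z=0$ & $-1$ & momentum conservation and a monotone kernel\\
$l=0$ & $\Re z=0$ & $0$ & energy conservation and a positive kernel\\
$l\ge2$ & $\Re z=7/12$ & $\le0$ & gain-loss cancellation and angular variance\\
\bottomrule
\end{tabular}
\end{table}

From this information we build a quadratic energy $\cE\ge0$ that is dissipated by the difference of any two small solutions of \eqref{heq}. The dissipation controls the initial difference, so $\cE$ must be coercive on such differences. On the other hand, $\kappa_1(s)=-1$ makes $\cE$ degenerate in the first harmonic. Differences of admissible data must therefore avoid an open cone, and this gives the theorem.

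\subsection{Challenges}
\ \par
The first difficulty is that the first harmonic alone does not decide the nonlinear problem. Small solutions are not known in advance to be unique, or to be comparable in size to their data. A harmonic with positive winding number could then arise spontaneously and cancel the obstruction through the quadratic terms. We must exclude this for every $l$.

The second difficulty is that $\kz$ is not an equilibrium, so $\cL$ has no evident sign. A negative square appears in $F_l$ on the line $\Re z=7/12$. But the separate gain and loss integrals converge only for $\Re z<1/6$, because of the high-low-low-high region. Their cancellation lets us reach that line.

\subsection{Notations}
\ \par
We write $X\lesssim Y$ for $X\le CY$. On $\cS$ we set $u\triangleq\omega_2-\mu=1-\omega_3$ and $v\triangleq\omega_3-\mu$, so that $0<u<1/2$. For $0<w<1$, we define
$$N(w)\triangleq\int_w^1n(t)\,dt=6(w^{-1/6}-1),\qquad J_\pm(w)\triangleq(1\pm w)^{-4/3}\int_w^1n(t)(1\pm t)^{1/3}dt,$$
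$$I\triangleq\int_0^1n(t)\big[(1+t)^{1/3}-(1-t)^{1/3}\big]dt.$$
In Chapters 2, 3 and 6, the letter $t$ is an integration variable and not time. The Hilbert space $H_s$ has norm
$$\|g\|_s^2\triangleq\int_0^\infty\!\!\int_{\mathbb S^2}\omega^{2s}|g|^2\,d\sigma\,\frac{d\omega}\omega.$$
The Mellin transform is $\widehat g(z)\triangleq\int_0^\infty\omega^{z-1}g\,d\omega$, and $g_l$ is the component of $g$ of degree $l$.

\subsection{Plan of the Article}
\ \par
Chapter 2 treats the cancellation and the harmonics $l=0,1$. Chapter 3 treats $l\ge2$. Chapter 4 turns the winding numbers into an a priori estimate, and Chapter 5 deduces the instability. Chapter 6 contains elementary lemmas, whose proofs are independent of the other chapters.

\section{Symbol Analysis Part I -- low harmonics}

\subsection{The Cancellation}
\ \par
\begin{prop}\label{strip}
Each $W_l$ is holomorphic on $|\Re z|<1/6$. For $l\ge1$, each of the sixteen terms of $F_l$ is bounded on $\cS$, uniformly in $l$ and in $0\le\Re z\le\min(1,l/2)$, so that \eqref{F} extends $W_l$ to this strip. On closed substrips of these domains, $W_l(z)\to-\nu$ uniformly as $|\Im z|\to\infty$. Moreover, $W_l\to-\nu$ uniformly on $0\le\Re z\le1$ as $l\to\infty$.
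\end{prop}

\begin{proof}
By Lemma \ref{Jlem}, $\int\mu^{-s}dm<\infty$ for $s<1/6$. This proves the first claim.

The terms with $j=0,3$ are bounded because $\omega_j\ge1/2$. Those with $j=1$ are bounded because $|\Pi^l_{i1}|\le(\mu/\omega_i)^{l/2}$, by \eqref{min}. For $j=2$, the dangerous region is $\omega_1<\omega_2\ll1$. There the gain $f_1f_2f_3$ contributes $x_0=1$ and the loss $f_0f_1f_2$ contributes $-x_3$. Keeping them together gives
\begin{equation}\label{cancel}
0\le\Delta+x_2=(1-x_3)+x_1\le\tfrac76u+\mu\le\tfrac76\omega_2,
\end{equation}
which absorbs $\omega_2^{-z}$.

For $i\ne j$, the image of $dm$ under $\log(\omega_i/\omega_j)$ is absolutely continuous. The limit in $\Im z$ is thus the Riemann--Lebesgue lemma. Also $|\sigma_i\cdot\sigma_j|<1$ almost surely, so $\Pi^l_{ij}\to0$ as $l\to\infty$. Dominated convergence gives the last claim.
\end{proof}

For $l=0,1$ we also need the kernel of $W_l$. In the terms $j\neq0$ of \eqref{W}, use Lemma \ref{fold} to normalize the larger of $\omega_0,\omega_j$ to $1$, and call the smaller one $w$. If $j=2,3$, the other two frequencies are $t$ and $1-w+t$, with $t>0$. If $j=1$, they are $t$ and $1+w-t$ in either order, with $0<t<(1+w)/2$. Write
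$$n=n(t),\qquad n_\pm=n\big(1\pm(w-t)\big),\qquad\mu=\min(w,t).$$
Then
\begin{equation}\label{kernel}
W_l(z)=-\nu+\int_0^1\big[a_l(w)w^{-z}+b_l(w)w^z\big]dw,
\end{equation}
where
\begin{align*}
a_l&=2n(w)\int_0^\infty\!\sqrt\mu\,\Pi^l_-\,(nn_-+n_--n)\,dt+2n(w)\int_0^{\frac{1+w}2}\!\sqrt\mu\,\Pi^l_+\,(nn_+-n_+-n)\,dt,\\
b_l&=2\int_0^\infty\!\sqrt\mu\,\Pi^l_-\big(nn_-+n(w)(n-n_-)\big)dt+2\int_0^{\frac{1+w}2}\!\sqrt\mu\,\Pi^l_+\big(nn_+-n(w)(n+n_+)\big)dt.
\end{align*}
Here $\Pi^0_\pm=1$, and \eqref{first} gives $\Pi^1_-=(w-\frac23\mu)/\sqrt w$ and $\Pi^1_+=-\mu/(3\sqrt w)$.

We always split these integrals at $t=w$. For $t<w$ we have $n_-\ge1\ge n_+$ and $n_-+n_+\ge2$. Over the part $t>w$ of the respective ranges, $nn_\pm$ integrates to $J_\pm$ by Lemma \ref{Jlem}, and $n\pm n_\pm$ integrates to $N$.

\subsection{The Dipole Case: $l=1$}
\ \par
\begin{prop}\label{l1}
$W_1$ has no zero on the imaginary axis, and $\kappa_1(0)=-1$.
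\end{prop}

\begin{proof}
We argue in three steps.
\step{Step 1. We prove $W_1(0)>0$.}
For $i\ne j$, put $g_{ij}\triangleq-\epsilon_i\epsilon_j\E[p_i\cdot p_j]$. By \eqref{first}, $g_{ij}>0$ and $g_{01}=g_{23}=\mu/3$. Momentum conservation gives $\sum_{i\ne j}g_{ij}=\omega_j$ for each $j$. Therefore, on $\cS$,
$$F_1(0)=\sum_{i<j}g_{ij}\Big(\frac{x_j}{r_j}-\frac{x_i}{r_i}\Big)\Big(\frac1{r_i}-\frac1{r_j}\Big)-\frac{2\mu\Delta}3\Big(\frac1{r_1}-\frac1{r_2r_3}\Big).$$
Every term of the sum is nonnegative. Keeping only the pair $(0,1)$ and using $r_2r_3\le1$, we get
$$F_1(0)\ge\frac\mu3(\mu^{-1/2}-1)(1-\mu^{2/3}-2\Delta).$$
This is positive, since $1-\mu^{2/3}\ge\frac23(1-\mu)$ and $\Delta\le\frac19(1-\mu)$ by Lemma \ref{Dlem}.

\step{Step 2. We prove a monotonicity property of the kernel.}
Put $a\triangleq w^{-1/2}a_1$ and $b\triangleq w^{1/2}b_1$. They are integrable by Proposition \ref{strip}. The part $t<w$ of $a$ is nonnegative, and $J_--J_+\ge-I$. Hence
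\begin{equation}\label{abound}
a\ge\tfrac23w^{-2/3}(J_--J_+)\ge-\tfrac23Iw^{-2/3},\qquad wa+\frac12\int_0^wa\ge-\tfrac53Iw^{4/3}.
\end{equation}
The part $t>w$ of $b$ equals $\frac23w^{3/2}(J_--J_++2n(w)N)$. After the substitution $t=w\theta$, the part $t<w$ equals $\frac{11}2w^{1/6}+b_*$, where
$$b_*\triangleq w^{4/3}\int_0^1(n(\theta)-1)\Big[2\sqrt\theta(1-\theta)n_-+\tfrac23\theta^{3/2}(n_--n_+)\Big]d\theta,\qquad n_\pm=n(1\pm w(1-\theta)).$$
Thus
$$b=\tfrac{27}2w^{1/6}-8w^{1/3}+\big(b_*+\tfrac23w^{3/2}J_-\big)-\tfrac23w^{3/2}J_+.$$
The function in parentheses is nonnegative and nondecreasing, by inspection and by Lemma \ref{Jlem}. Its contribution to $wb-\frac12\int_0^wb$ is therefore nonnegative. Since $J_+\le2^{1/3}N$ and $w(1-w^{1/6})\le1/(6e)$, we also have $0\le\frac23w^{3/2}J_+\le\frac13w^{1/3}$. It follows that
\begin{equation}\label{bbound}
wb-\frac12\int_0^wb\ge\tfrac{54}7w^{7/6}-5w^{4/3}-\tfrac13w^{4/3}\ge2w^{4/3}.
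\end{equation}
Now set
$$H(y)\triangleq w^{1/2}\int_0^wa+w^{-1/2}\int_0^wb,\qquad w=e^{-y}.$$
This function is integrable on $(0,\infty)$ because $a,b_1\in L^1$. By \eqref{abound}, \eqref{bbound} and $I<0.88$ (Lemma \ref{Jlem}), we have $-H'\ge(2-\frac53I)w^{5/6}>0$. So $H$ decreases strictly to $0$.

\step{Step 3. We compute the winding number.}
We have $\sum_i\epsilon_ir_i\Pi^1_{ij}=\E[\sum_i\epsilon_ip_i\cdot\sigma_j]=0$, so $W_1(1/2)=0$ by \eqref{F}. With $\zeta=z-1/2$, formula \eqref{kernel} becomes
$$W_1(z)=\int_0^1\big[a\,(w^{-\zeta}-1)+b\,(w^\zeta-1)\big]dw.$$
Insert $w^{\mp\zeta}-1=\pm\zeta\int_0^{\log(1/w)}e^{\pm\zeta y}dy$ and take $z=i\tau$. By Fubini's theorem,
$$\Im\frac{W_1(i\tau)}{i\tau-1/2}=\int_0^\infty H(y)\sin(\tau y)\,dy>0\qquad\mbox{for }\tau>0,$$
where the sign follows by pairing consecutive half-periods. In particular $W_1(i\tau)\neq0$.

The quotient is negative at $\tau=0$ by Step 1, and is asymptotic to $i\nu/\tau$ as $\tau\to\infty$. Its argument thus goes from $\pi$ to $\pi/2$. So does the argument of $i\tau-1/2$. Hence $\arg W_1(i\tau)$ changes by $-\pi$ on $[0,\infty)$, and by the same amount on $(-\infty,0]$ by conjugate symmetry.
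\end{proof}

\subsection{The Isotropic Case: $l=0$}
\ \par
The next statement belongs to the isotropic theory \cite{EMV1,CDG,CKN}. We give a direct proof to keep the paper self-contained.

\begin{prop}\label{l0}
For all small $s>0$, $W_0$ has no zero on $\Re z=s$, and $\kappa_0(s)=0$.
\end{prop}

\begin{proof}
Put $D_z\triangleq\sum_i\epsilon_i\omega_i^z$, so that $F_0(z)=D_z\sum_j(\Delta-\epsilon_jx_j)\omega_j^{-z}$.
\step{Step 1. We locate two zeros.}
Since $D_0=0$, $\Delta>0$ and $\mu<\omega_2\omega_3$, we have
\begin{equation}\label{zero}
W_0(0)=0,\qquad W_0'(0)=6\int_\cS\Delta\log\frac\mu{\omega_2\omega_3}\,dm<0.
\end{equation}
By \eqref{cancel}, the terms $j\ne1$ of $\int F_0\,dm$ are holomorphic on $0<\Re z<7/6$. The term $j=1$ equals
$$\int_0^1\mu^{-2/3-z}\big[G(\mu,z)-G(0,z)\big]d\mu+\frac{G(0,z)}{1/3-z},\qquad G(\mu,z)\triangleq\int_\mu^{\frac{1+\mu}2}D_z(1-x_2-x_3)n_2n_3\,d\omega_2.$$
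The integrand of $G$ is $O(\omega_2^{-1/6})$. Apart from the term $\mu^z$ in $D_z$, its $\mu$-derivative is $O(\omega_2^{-7/6})$. Hence $|G(\mu,z)-G(0,z)|\lesssim\mu^{\Re z}+\mu^{5/6}$, locally uniformly in $z$. So $W_0$ continues meromorphically to $0<\Re z<7/6$. Since $D_1=0$, this continuation satisfies $W_0(1)=0$.

\step{Step 2. We bound the kernels.}
The formulas after \eqref{kernel} give
\begin{align*}
a_0&=2w^{-2/3}(J_-+J_+-2N)+2n(w)\int_0^w\sqrt t\,\big[n(n_-+n_+-2)+n_--n_+\big]dt,\\
b_0&=2w^{1/3}\int_0^1(\theta^{-2/3}-\theta^{1/2})(n_-+n_+)\,d\theta+2\sqrt w\,(J_-+J_+)\triangleq b_A+b_B,
\end{align*}
with $t=w\theta$ in $b_A$. The integral term in $a_0$ is nonnegative, and is $O(w^{7/6})$ as $w\to0$. Put
$$a_*\triangleq2\int_0^1n(t)\big[2-(1+t)^{1/3}-(1-t)^{1/3}\big]dt,\qquad a_r\triangleq a_0+a_*w^{-2/3}.$$
The integrands defining $a_*$ and $I$ are nonnegative. Also $(1\pm w)^{-4/3}\ge1\mp\frac43w$, with error $O(w^2)$. Inserting this in the definition of $J_\pm$, we obtain
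\begin{equation}\label{ar}
a_r\ge-\tfrac83Iw^{1/3}\mbox{ on }(0,1),\qquad a_r=O(w^{1/3})\mbox{ as }w\to0.
\end{equation}
By convexity of $n$, the function $w^{-1/3}b_A$ is nondecreasing and at least $28/3$. By Lemma \ref{Jlem}, the function $w^{5/6}b_B$ is nondecreasing and $b_B\ge\frac32w^{1/3}$.

\step{Step 3. We remove the pole.}
By \eqref{ar}, the continuation of $W_0$ is
$$W_0(z)=-\nu+\frac{a_*}{z-1/3}+\int_0^1(a_rw^{-z}+b_0w^z)\,dw.$$
Consider
$$\widetilde W(z)\triangleq\frac{z-1/3}{z-1}W_0(z)=W_0(z)+\frac23\,\frac{W_0(z)-W_0(1)}{z-1}.$$
The terms containing $a_*$ cancel. By Fubini's theorem, $\widetilde W=-\nu+\int_0^1(\widetilde aw^{-z}+\widetilde bw^z)\,dw$ on the imaginary axis, where
$$\widetilde a\triangleq a_r+\frac23\int_0^w\frac{a_r(t)}t\,dt,\qquad\widetilde b\triangleq b_0-\frac2{3w^2}\int_0^wt\,b_0(t)\,dt.$$
Step 2 and $I<0.88$ give
$$\widetilde a\ge-8Iw^{1/3}\ge-7.04\,w^{1/3},\qquad\widetilde b\ge\tfrac57b_A+\tfrac37b_B\ge\big(\tfrac{20}3+\tfrac9{14}\big)w^{1/3}\ge7.3\,w^{1/3}.$$
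Since $\widetilde W(0)=0$, we conclude that
$$\Re\widetilde W(i\tau)=-\int_0^1(\widetilde a+\widetilde b)\big(1-\cos(\tau\log w)\big)dw<0\qquad\mbox{for }\tau\ne0.$$
The factor $(i\tau-1/3)/(i\tau-1)$ has positive real part. Hence $W_0(i\tau)\notin[0,\infty)$ for $\tau\ne0$.

By \eqref{zero}, in a small disc about $0$ the function $W_0$ is real only on the real axis, and it is negative for $z>0$. Outside that disc we use continuity and the limit $-\nu$. It follows that, for small $s>0$, the curve $W_0(s+i\tau)$ avoids $[0,\infty)$.
\end{proof}

\section{Symbol Analysis Part II -- high harmonics}

In this chapter $l\ge2$ and $\Re z=7/12$. We regard $\Pi^l$ as a $4\times4$ Gram matrix depending on a point of $\cS$.

\subsection{Completing the Square}
\ \par
\begin{lemma}\label{square}
Suppose that $d_j\ge0$ are functions on $\cS$ such that $\Pi^l-\operatorname{diag}(d_0,\dots,d_3)$ is positive semidefinite. Then
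$$\frac12\Re W_l(z)\le-\int_\cS\Big(\frac89d_0+\sum_{j=1}^3d_jx_j\Big)dm+\frac12\Big(1+\frac3{2l+1}\Big)+0.36.$$
\end{lemma}

\begin{proof}
Choose vectors $V_j\in\mathbb C^4$ with $\langle V_i,V_j\rangle=\omega_i^z\omega_j^{\bar z}(\Pi^l_{ij}-d_j\delta_{ij})$. Put $S\triangleq\sum\epsilon_jV_j$ and $U\triangleq V_0+n_2V_2+n_3V_3$. Since $\omega_j^{-z}=n_j\omega_j^{\bar z}$, we have
$$F_l(z)=\sum_jd_j(\epsilon_j\Delta-x_j)-|S|^2+\Delta\langle S,n_1V_1\rangle+\Delta\langle S,U\rangle.$$
By \eqref{min} and $l/2\ge7/12$,
$$\Re\langle S,n_1V_1\rangle\le1-d_1+\frac3{2l+1}.$$
Next, $|U|\le1+\sqrt{n_2}+\sqrt{n_3}\le\sqrt{n_2}+\frac52$ and $0<\Delta\le\frac19$. Hence
$$-|S|^2+\Delta\Re\langle S,U\rangle\le\tfrac14\Delta^2|U|^2\le\tfrac12\Delta^2n_2+\tfrac{25}{72}\Delta.$$
Altogether,
$$\Re F_l\le-\frac89d_0-\sum_{j=1}^3d_jx_j+\Big(1+\frac3{2l+1}\Big)\Delta+\frac12\Delta^2n_2+\frac{25}{72}\Delta.$$
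It remains to insert $\int\Delta\,dm\le1/2$ and $\int\Delta^2n_2\,dm\le0.37$ from Lemma \ref{Dlem}.
\end{proof}

\subsection{The Dissipative Case: $l\ge2$}
\ \par
\begin{prop}\label{l2}
For $l\ge2$ and $\Re z=7/12$, we have $\Re W_l(z)<0$.
\end{prop}

\begin{proof}
If $\phi=\phi(\mu)\ge0$, then Lemma \ref{Jlem} gives
$$\int_\cS\phi\,dm\ge\Lambda(\phi)\triangleq\int_0^1\phi\,\mu^{-2/3}(1-\mu)N(\mu)\,d\mu.$$
Direct integration yields $\Lambda(\mu^k)=[(k+\frac13)(k+\frac16)]^{-1}-[(k+\frac43)(k+\frac76)]^{-1}$. In particular,
$$\Lambda(\mu)>0.445,\qquad\Lambda(\mu^2)<0.1031,\qquad\Lambda(\mu^3)>0.039,\qquad\Lambda(\mu^{7/6})>0.328.$$

\step{Case 1. $l=2$}
By Lemma \ref{gram}(i), we may take $d_j=2\mu/\omega_j-\frac65(\mu/\omega_j)^2$. Then $d_jx_j\ge\frac45\mu\omega_j^{1/6}\ge\frac45\mu^{7/6}$. The integral in Lemma \ref{square} is therefore at least
$$\tfrac89\Lambda\big(2\mu-\tfrac65\mu^2\big)+\tfrac{12}5\Lambda(\mu^{7/6})>1.4.$$
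The remaining terms add up to $1.16$.

\step{Case 2. $l\ge3$}
By Lemma \ref{gram}(ii), the integral is at least
$$\tfrac89\Lambda\big(\tfrac{16}5\mu-\tfrac{24}5\mu^2+\tfrac{12}7\mu^3\big)+\tfrac57\Lambda(\mu^{7/6})>0.885+0.234>1.11.$$
The remaining terms add up to at most $\frac57+0.36<1.08$.
\end{proof}

\subsection{Conclusion}
\ \par
\begin{prop}\label{index}
There is $s\in(0,1/6)$ such that no $W_l$ vanishes on $\Re z=s$, $\kappa_l(s)\le0$ for all $l$, and $\kappa_1(s)=-1$.
\end{prop}

\begin{proof}
For $l=0,1$, every small $s$ works by Propositions \ref{strip}, \ref{l1} and \ref{l0}. Choose such an $s$ that is not the real part of any of the countably many zeros of the $W_l$, $l\ge2$. For these $l$, Proposition \ref{l2} gives $\kappa_l(7/12)=0$. By the argument principle, $\kappa_l(7/12)-\kappa_l(s)$ is the number of zeros of $W_l$ between the two lines. Hence $\kappa_l(s)\le0$.
\end{proof}

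This $s$ is fixed from now on.

\section{Proof of the A Priori Estimate}

\begin{lemma}\label{nonlin}
If $f/\kz$ is bounded, then $\mathcal C[f]$ converges absolutely a.e.\ and $|\mathcal C[f]|\lesssim\|f/\kz\|_{L^\infty}^3|p|^{-3}$. We have $\cQ(0)=0$, and $\cL$ is bounded on $H_s$. If $|h|,|h'|\le M\le1$, then $|\cQ(h)|\lesssim M$ and
$$\|\cQ(h)-\cQ(h')-\cL(h-h')\|_s\lesssim M\|h-h'\|_s.$$
\end{lemma}

\begin{proof}
Define the positive operator
$$\mathcal Mg(\omega,\sigma)\triangleq\iint_{\omega_0=1}\sqrt\mu\,n_1n_2n_3\sum_kx_k\sum_j\E[g(\omega\omega_j,\sigma_j)|\sigma_0=\sigma]\,d\omega_2d\omega_3.$$
Each conditional expectation is a contraction on $L^2(\mathbb S^2)$. By Minkowski's inequality and Lemma \ref{fold}, the norm of $\mathcal M$ on $H_s$ is at most
$$2\int_\cS\sum_kx_k\sum_{i,j}(\omega_i/\omega_j)^s\,dm\lesssim\int_\cS\mu^{-s}dm<\infty.$$
In the same way $\mathcal M$ is bounded on $L^\infty$, which gives the first claim. Lemma \ref{fold} also gives $\cQ(0)=2\int\sum_i\epsilon_i\Delta\,dm=0$. The rest follows from the pointwise bounds $|\cL g|\le\mathcal M|g|$ and $|\cQ(h)-\cQ(h')-\cL(h-h')|\le3M\mathcal M|h-h'|$.
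\end{proof}

The next construction is an approximate form of the factorization used to solve the linearized equation in \cite{BZ,EMV1}. We let the multiplier vanish in order to accommodate negative winding numbers.

\begin{lemma}\label{mult}
There are $c>0$ and holomorphic functions $B_l$ on $|\Re\zeta|<1/2$, bounded uniformly in $l$, such that for all real $\tau$,
$$B_l(i\tau)\ge0,\qquad B_1(i\tau)\lesssim\tau^2,\qquad\Re\big[W_l(s+i\tau)\overline{B_l(-\tfrac16+i\tau)}\big]\le-c.$$
\end{lemma}

\begin{proof}
For large $l$ we take $B_l=1$, by Proposition \ref{strip}. Fix one of the finitely many other $l$, including $l=1$, and put $k\triangleq-\kappa_l(s)\ge0$.

The function $Z(\zeta)\triangleq\zeta^2/(\zeta^2-1)$ equals $\tau^2/(1+\tau^2)$ at $\zeta=i\tau$. It has winding number $-1$ on $\Re\zeta=-1/6$. Therefore $-W_l(s+i\tau)Z(-\frac16+i\tau)^{-k}$ has a continuous argument $\vartheta(\tau)$ that tends to $0$ at $\pm\infty$.

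Fourier transforms of $L^1$ functions are dense in $C_0(\R)$. So there is $\chi\in C_c(\R\setminus\{0\})$, with $\chi(-y)=\overline{\chi(y)}$, such that $\vartheta_1(\tau)\triangleq\int\chi(y)e^{i\tau y}dy$ satisfies $|\vartheta-\vartheta_1|\le\pi/4$. Define
$$\phi(\zeta)\triangleq-i\int_\R\frac{\chi(y)}{\sinh(y/6)}e^{\zeta y}dy.$$
This function is entire and bounded on vertical strips. It is real on the imaginary axis, and $\Im\phi(-\frac16+i\tau)=\vartheta_1(\tau)$. Then $B_l\triangleq Z^ke^\phi$ has all the required properties.
\end{proof}

We define the energy
$$\cE(g)\triangleq\frac1{2\pi}\sum_l\int_\R B_l(i\tau)\big\|\widehat g_l(s+\tfrac16+i\tau)\big\|^2_{L^2(\mathbb S^2)}d\tau,\qquad0\le\cE(g)\lesssim\|g\|_{s+1/6}^2.$$

\begin{prop}\label{apriori}
There are $c_0,C_0>0$ with the following property. Let $T>0$ and $\rho\ge0$. Suppose that $g(t)$ is bounded in $H_s$ on $[0,T]$, that $g^{\rm in}\in H_s\cap H_{s+1/3}$, and that
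$$g(t)=g^{\rm in}+\omega^{-1/3}\int_0^t(\cL g+R)\,dt',\qquad\|R(t)\|_s\le c_0\|g(t)\|_s+\rho.$$
Then
\begin{equation}\label{key}
\big\|\mathbf 1_{\omega\le T^3}\,g^{\rm in}\big\|_{s+1/6}^2\le C_0\big(\cE(g^{\rm in})+T\rho^2\big).
\end{equation}
\end{prop}

\begin{proof}
Let $B$ multiply $\widehat g_l(z)$ by $B_l(z-s-\frac16)$. By the Paley--Wiener theorem, $B$ maps $H_s\cap H_{s+1/3}$ to itself, and it can be computed on any line $s\le\Re z\le s+\frac13$. It is bounded for $\|\cdot\|_s$ and symmetric for $(\cdot,\cdot)_{s+1/6}$, and $\cE(g)=(g,Bg)_{s+1/6}$. Hence
$$\cE(g(t_2))-\cE(g(t_1))=\Re\Big(\int_{t_1}^{t_2}(\cL g+R)\,dt,\ B\big(g(t_1)+g(t_2)\big)\Big)_s.$$
The function $g$ is continuous in $H_{s+1/3}$ and bounded in $H_s$, so it is weakly continuous in $H_s$. Thus $\cE(g(t))$ is Lipschitz, with derivative $2\Re(\cL g+R,Bg)_s$ almost everywhere. On $H_s$, the operator $\cL$ multiplies $\widehat g_l$ by $W_l$. Plancherel's theorem and Lemma \ref{mult} now give, for small $c_0$,
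$$\frac d{dt}\cE(g)\le-2c\|g\|_s^2+C\|R\|_s\|g\|_s\le-c\|g\|_s^2+C\rho^2.$$
Since $\cE\ge0$ and $\cL$ is bounded, it follows that
\begin{equation}\label{diss}
\int_0^T\big(\|g\|_s^2+\|\omega^{1/3}\partial_tg\|_s^2\big)dt\lesssim\cE(g^{\rm in})+T\rho^2.
\end{equation}
For $\omega\le T^3$, average $g^{\rm in}=g(t)-\int_0^t\partial_tg$ over $t\in[0,\omega^{1/3}]$. By the Cauchy--Schwarz inequality,
$$\omega^{1/3}|g^{\rm in}|^2\le2\int_0^T\big(|g|^2+|\omega^{1/3}\partial_tg|^2\big)dt.$$
Integrate this against $\omega^{2s-1}d\omega\,d\sigma$ and use \eqref{diss}.
\end{proof}

\section{Proof of Instability}

We can now state the full result. Part (ii) is Theorem \ref{main}. Part (iii) imposes no equation at the lowest frequencies, so it allows any damping there.

\begin{theorem}\label{full}
There are $\delta,\gamma,c>0$ and a function $\psi\in C_c^\infty(\{0<|p|<1\})$ of the form $(e\cdot p)\Psi(|p|)$ such that the following hold.
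\begin{enumerate}[label=(\roman*),itemsep=4pt]
\item For all $\eta\ne0$ and $\lambda>0$, no solution on $[0,\lambda^{2/3}]$ with datum $\kz\,(1+\eta\psi(\cdot/\lambda))$ takes all its values in $\cU_\delta$.
\item The set of $h^{\rm in}\in\mathcal D$ for which $\kz(1+h^{\rm in})$ has a solution with values in $\cU_\delta$, on some interval $[0,T]$ with $T>0$, is meagre.
\item Let $0<\varepsilon<\operatorname{dist}(0,\operatorname{supp}\psi)$. Suppose that $f=\kz(1+h)$ satisfies \eqref{sol} on $[0,1]$ for almost every $|p|>\varepsilon$, with datum $\kz(1+\eta\psi)$. Then
$$\sup_{0\le t\le1}\|h(t)\|_{L^\infty}\ge\min\big(\delta,\,c|\eta|\varepsilon^{-\gamma}\big).$$
\end{enumerate}
\end{theorem}

\begin{proof}
We argue in four steps.
\step{Step 1. The singular point cannot move.}
Let $f$ be a solution with datum $\kz(1+h^{\rm in})$, where $h^{\rm in}$ is bounded and compactly supported. Suppose that $f(t)\in\cU_\delta$ on $[0,T]$, with parameters $A(t),q(t)$. By Lemma \ref{nonlin} and translation invariance,
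$$|\partial_tf|\lesssim|p-q(t)|^{-3}\lesssim f^{9/7}\qquad\mbox{for a.e. }(t,p).$$
For a.e.\ $p$, the function $f(\cdot,p)$ is thus positive, by Gronwall's inequality, and
$$|f(t,p)^{-2/7}-f(t',p)^{-2/7}|\lesssim|t-t'|.$$
Fix $t,t'$ and let $p\to q(t')$ outside a null set. We get $|q(t)-q(t')|\lesssim|t-t'|^{3/2}$. Hence $q$ is constant, and equal to $q(0)=0$.

Write $f=\kz(1+h)$. Then
\begin{equation}\label{tail}
|h(t)-h^{\rm in}|\lesssim t\,\omega^{-1/3}.
\end{equation}
Letting $|p|\to\infty$ gives $|A(t)^{-1}-1|\le\delta$, and therefore $|h|\le4\delta$. This bound and \eqref{tail} show that $h(t)$ is bounded in $H_s$, since $0<s<1/3$.

Let $h,h'$ be two such solutions on $[0,T]$, and put $g=h-h'$. If $\delta$ is small enough, Lemma \ref{nonlin} lets us apply Proposition \ref{apriori} with $\rho=0$. Thus
\begin{equation}\label{cone}
\big\|\mathbf 1_{\omega\le T^3}\,g^{\rm in}\big\|_{s+1/6}^2\le C_0\,\cE(g^{\rm in}).
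\end{equation}

\step{Step 2. We construct $\psi$ and prove (i).}
Take a unit vector $e$ and a nonzero real $\varphi\in C_c^\infty(-\infty,0)$. Put
$$\psi\triangleq\omega^{-s-1/6}\varphi(\log\omega)\,e\cdot\sigma.$$
Then $\|\psi\|^2_{s+1/6}=\frac{4\pi}3\|\varphi\|_{L^2}^2$. On the other hand, $B_1(i\tau)\lesssim\tau^2$ gives $\cE(\psi)\lesssim\|\varphi'\|_{L^2}^2$. After stretching $\varphi$, we obtain
\begin{equation}\label{psi}
C_0\,\cE(\psi)\le\tfrac12\|\psi\|^2_{s+1/6}.
\end{equation}
Both sides are multiplied by the same factor when $\psi$ is replaced by $\eta\psi(\cdot/\lambda)$. This function is supported in $\omega\le\lambda^2$, so it violates \eqref{cone} for $T=\lambda^{2/3}$. Taking $h'=0$ in Step 1 proves (i).

\step{Step 3. We prove (ii).}
Let $\mathcal A_T$ be the closure in $\mathcal D$ of the set of $h^{\rm in}$ that have a solution on $[0,T]$ with values in $\cU_\delta$. The space $\mathcal D$ embeds continuously in $H_{s+1/6}$. Hence the difference of any two elements of $\mathcal A_T$ satisfies \eqref{cone}.

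Let $T\le1$. If $h^{\rm in}$ were an interior point of $\mathcal A_T$, then $h^{\rm in}+\eta\psi(\cdot/T^{3/2})$ would lie in $\mathcal A_T$ for small $\eta$. This contradicts Step 2. So $\bigcup_{k\ge1}\mathcal A_{1/k}$ is meagre.

\step{Step 4. We prove (iii).}
Suppose that $M\triangleq\sup_t\|h(t)\|_{L^\infty}\le\delta$, and put $g\triangleq\mathbf 1_{|p|>\varepsilon}h$. The bound \eqref{tail} holds for $|p|>\varepsilon$, so $g$ is bounded in $H_s$. It solves $\omega^{1/3}\partial_tg=\cL g+R$, where
$$R=(\cQ(h)-\cL h)+\cL(h-g)-\mathbf 1_{|p|\le\varepsilon}\cQ(h).$$
Since $\|\mathbf 1_{|p|\le\varepsilon}\|_s\lesssim\varepsilon^{2s}$, Lemma \ref{nonlin} gives $\|R\|_s\lesssim\delta\|g\|_s+M\varepsilon^{2s}$. For small $\delta$, \eqref{key} and \eqref{psi} yield $|\eta|\lesssim M\varepsilon^{2s}$. This is (iii) with $\gamma=2s$.
\end{proof}

\section{Auxiliary Results}

\subsection{Spherical Averages on the Resonant Set}
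\ \par
The first part of the next lemma is the classical computation behind the isotropic equation.

\begin{lemma}\label{angles}
Let $r_1$ be the smallest radius, and let $k\ne1$. Under $\E$, the length of $\xi=p_1+\epsilon_kp_k$ is uniform on $[r_k-r_1,r_k+r_1]$. Given $\xi$, the pair $(p_1,p_k)$ and the remaining pair are independent, and the law of each is invariant under rotations about $\xi$. Moreover,
\begin{equation}\label{min}
\Pi^l_{1k}=\frac{(-\epsilon_kr_1/r_k)^l}{2l+1}.
\end{equation}
For any ordering of the radii, the measure in \eqref{wke}, including the factor $\pi^{-2}$, is $\sqrt{\mu/\omega_0}\,\E[\,\cdot\,|\sigma_0]\,d\omega_2d\omega_3$. For $i\ne j$,
\begin{equation}\label{first}
\E[p_i\cdot p_j]=\begin{cases}-\mu/3&\mbox{if }\epsilon_i=\epsilon_j,\\ \min(\omega_i,\omega_j)-2\mu/3&\mbox{if }\epsilon_i\ne\epsilon_j.\end{cases}
\end{equation}
\end{lemma}

\begin{proof}
We have $\iint\delta(\xi-r\sigma-r'\sigma')\,d\sigma d\sigma'=2\pi/(rr'|\xi|)$ for $|r-r'|<|\xi|<r+r'$, and the integral vanishes for other $|\xi|$. Apply this to both pairs. The product of the two factors $|\xi|^{-1}$ cancels the radial Jacobian, so $|\xi|$ is uniform on the intersection of the two intervals. The statement about the conditional law follows from the same factorization.

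If $r_1$ is smallest, then $r_0$ is largest, and the resonance gives $r_0+r_1\le r_2+r_3$. It follows that the intersection is $[r_k-r_1,r_k+r_1]$. The total angular mass is then $32\pi^3\sqrt\mu/(r_0r_1r_2r_3)$. Together with $dp_j=\frac12r_j\,d\omega_jd\sigma_j$, this gives the stated measure.

The variable $\sigma_1\cdot\sigma_k$ has density $r_k/(2|\xi|)$ on $[-1,1]$. The generating function of the $P_l$ then gives \eqref{min}. Finally, \eqref{first} follows by expanding $\E|\xi|^2=\omega_k+\mu/3$ in terms of either pair.
\end{proof}

\begin{lemma}\label{leg}
For $l\ge3$, we have $1-P_l^2\ge\frac45(1-P_3^2)$ on $[-1,1]$.
\end{lemma}

\begin{proof}
It suffices to show $P_l^2\le\max(P_3^2,\frac15)$ on $[0,1]$. We use two theorems of Szeg\H o. The successive relative maxima of $|P_l(y)|$ decrease as $y$ decreases from $1$ to $0$ \cite[Theorem 7.3.1]{Sz}. The first interior maximum is a decreasing function of $l$ \cite{Sz2}. For $l=3$ it equals $1/\sqrt5$. So $P_l^2\le\frac15$ between $0$ and the largest zero of $P_l$.

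Beyond that zero, $P_0,\dots,P_l$ are nonnegative, by interlacing. The Christoffel--Darboux identity $(k+1)(P_k-P_{k+1})=(1-y)\sum_{j\le k}(2j+1)P_j$ then gives $0\le P_l\le P_3$.
\end{proof}

\begin{lemma}\label{gram}
On $\cS$, the matrix $\Pi^l-\operatorname{diag}(d_j)$ is positive semidefinite, and all $d_j\ge0$, in the following cases:
\begin{enumerate}[label=(\roman*),itemsep=4pt]
\item $l=2$ and $d_j=2\mu/\omega_j-\frac65(\mu/\omega_j)^2$;
\item $l\ge3$, $d_0=\frac{16}5\mu-\frac{24}5\mu^2+\frac{12}7\mu^3$, $d_1=\frac57$ and $d_2=d_3=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Put $X_k\triangleq p_1\cdot p_k$. By \eqref{min}, $\E X_2=\E X_3=\mu/3$ and $\E X_k^2=\frac13\mu\omega_k+\frac2{15}\mu^2$. The conservation laws give
$$p_0\cdot p_2=u+X_3,\qquad p_0\cdot p_3=v+X_2,\qquad p_2\cdot p_3=X_0.$$
Choose $q_2\perp q_3$ with $|q_2|^2=u$ and $|q_3|^2=v$, and set $q_1=0$, $q_0=q_2+q_3$. Using $\mu+u+v=1$, we find
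$$\omega_i\omega_j\Pi^2_{ij}=\tfrac12\big(3(q_i\cdot q_j)^2-|q_i|^2|q_j|^2\big)+\tfrac15\mu^2+\big(2\mu\omega_j-\tfrac65\mu^2\big)\delta_{ij}.$$
The first term is $\frac32$ times the Gram matrix of the tensors $q_j\otimes q_j-\frac13|q_j|^2\mathrm{Id}$. The constant matrix is also positive semidefinite. This proves (i).

(ii) Let $\xi=p_0+p_1$ and $y_j\triangleq\sigma_j\cdot\xi/|\xi|$. Let $Y$ be a real harmonic of degree $l$ with mean square one, so that $\Pi^l$ is the Gram matrix of the $Y(\sigma_j)$. By Lemma \ref{angles} and the Funk--Hecke formula, the two functions
$$Y(\sigma_j)-P_l(y_j)Y(\xi/|\xi|),\qquad j=0,1,$$
are orthogonal to every function of $(p_2,p_3)$. Hence $\Pi^l$ dominates their Gram matrix
$$\Gamma_{ij}=\Pi^l_{ij}-\E[P_l(y_i)P_l(y_j)],\qquad i,j\in\{0,1\},$$
extended by zero.

Write $y=y_1$. Then $y_0=\sqrt{1-\mu(1-y^2)}$ and $|\xi|=y_0+r_1y$. So $y$ has density $\frac12(1+r_1y/y_0)$, and even functions of $y$ are averaged uniformly. Thus $\Gamma_{11}=1-\frac1{2l+1}\ge d_1+\frac17$. By Lemma \ref{leg},
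$$\Gamma_{00}\ge\frac45\int_0^1\big(1-P_3(y_0)^2\big)dy=\frac45\Big(4\mu-6\mu^2+\frac{20}7\mu^3\Big)=d_0+\frac47\mu^3.$$
Finally, $\E[P_l(y_0)P_l(y)]=\frac12\int_{-1}^1QP_l\,dy$, where $Q=P_l(y_0)$ for even $l$ and $Q=r_1yP_l(y_0)/y_0$ for odd $l$. In both cases $Q-r_1^lP_l$ is a polynomial in $y$ of degree less than $l$. The expectation is therefore $r_1^l/(2l+1)$. With \eqref{min}, we get
$$\Gamma_{01}^2\le\tfrac4{49}\mu^3\le(\Gamma_{00}-d_0)(\Gamma_{11}-d_1).$$
The function $d_0/\mu$ decreases on $[0,1]$ to $\frac4{35}$, so $d_0\ge0$.
\end{proof}

\subsection{Integrals over the Frequencies}
\ \par
\begin{lemma}[Zakharov transformation, see \cite{ZLF}]\label{fold}
Let $\Phi$ be homogeneous of degree $-3$ on the cone $\{\omega_j>0,\ \omega_0+\omega_1=\omega_2+\omega_3\}$. Assume that it is nonnegative, or integrable on one slice $\{\omega_j=1\}$. Then its integral over that slice, with respect to any two of the other variables, does not depend on $j$. Consequently, the integral over $\{\omega_0=1\}$ equals the integral over $\cS$ of the sum of the eight relabelings of $\Phi$ that preserve the cone.
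\end{lemma}

\begin{proof}
Lebesgue measure in any three of the variables defines the same measure on the cone. Its product with $\Phi$ is dilation invariant. The slice integral is the mass of $\{1\le\omega_j<e\}$, and each of these sets is a fundamental domain for dilation by $e$. For the last claim, split the cone into its eight orderings and normalize the largest variable in each.
\end{proof}

The lemma applies to \eqref{W} because $\sqrt\mu\,n_0n_1n_2n_3\,x_k$ has degree $-3$. Each index $i$ plays the role of $0$ twice, with the sign $\epsilon_i$. This gives \eqref{F}.

\begin{lemma}\label{Jlem}
We have
$$J_-(w)=\int_w^\infty n(t)n(1-w+t)\,dt,\qquad J_+(w)=\int_w^{\frac{1+w}2}n(t)n(1+w-t)\,dt.$$
In particular, the $\mu$-marginal of $dm$ is $\mu^{-2/3}J_+(\mu)\,d\mu$. Moreover:
\begin{enumerate}[label=(\roman*),itemsep=4pt]
\item $(1-w)N\le J_+\le2^{1/3}N$ and $J_-\ge\frac34w^{-1/6}$;
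\item $w^{4/3}J_-$ and $w^{4/3}(J_-+J_+)$ are nondecreasing;
\item $I<0.88$.
\end{enumerate}
\end{lemma}

\begin{proof}
The two identities follow by taking the ratio of the two arguments of $n$ as the new variable. The bounds on $J_+$ are immediate from its definition. With $L=1/w-1$, scaling gives
$$w^{4/3}J_-=\int_1^\infty n(t)n(t+L)\,dt,\qquad w^{4/3}J_+=\int_1^{1+L/2}n(t)n(L+2-t)\,dt.$$
The first integral decreases in $L$. It is at least $\frac34w^{7/6}$ because $t+L\le t/w$.

Now differentiate the sum in $L$. Use $n'<0$, together with $n(t)\ge n(t+L)$ in the first integral and $n(t)\ge n(1+L/2)$ in the second. The derivative is at most
$$-\tfrac12n(1+L)^2+\tfrac12n(1+\tfrac L2)^2+n(1+\tfrac L2)\big[n(1+L)-n(1+\tfrac L2)\big]=-\tfrac12\big[n(1+L)-n(1+\tfrac L2)\big]^2.$$
This proves (i) and (ii).

For (iii), write $(1+t)^{1/3}-(1-t)^{1/3}=\frac23t+\sum_{k\ge3}c_kt^k$, where $c_k\ge0$. Since $2^{1/3}<1.26$,
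$$I=\frac45+\sum_{k\ge3}\frac{c_k}{k-1/6}\le\frac45+\frac{24}{17}\sum_{k\ge3}\frac{c_k}{k+1}=\frac45+\frac{24}{17}\Big(\frac32(2^{1/3}-1)-\frac13\Big)<0.88.$$
\end{proof}

\begin{lemma}\label{Dlem}
On $\cS$ we have $0<\Delta\le\frac19(1-\mu)$. Moreover,
$$\int_\cS\Delta\,dm\le\frac12,\qquad\int_\cS\Delta^2n_2\,dm\le0.37.$$
\end{lemma}

\begin{proof}
We have $\Delta=\frac7{36}\int_0^u\!\int_0^v(\mu+t+t')^{-5/6}dt\,dt'>0$. Dropping $\mu$ gives
$$\Delta\le(u+v)^{7/6}-u^{7/6}-v^{7/6}\le(1-2^{-1/6})(u+v)^{7/6}\le\tfrac19(1-\mu).$$
Next, $\Delta n_2n_3=(1+\mu^{7/6})n_2n_3-n_2-n_3$. Using $(\frac{1+t}{1+\mu})^{1/3}\le1+\frac{t-\mu}{3(1+\mu)}$, we find
$$0\le\int_\mu^{\frac{1+\mu}2}\Delta n_2n_3\,d\omega_2=(1+\mu^{7/6})J_+(\mu)-N(\mu)\le\frac1{1+\mu}\int_\mu^1n(t)\Big(\mu^{7/6}+\frac t3-\frac{4\mu}3\Big)dt.$$
The last integral is thus nonnegative, so we may drop the factor $1/(1+\mu)$. Integration against $\mu^{-2/3}d\mu$ gives $\frac12+\frac67-\frac67=\frac12$.

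Finally,
$$\Delta=(1-x_3)-(x_2-x_1)\le\tfrac76u-u^{7/6}\le\tfrac{49}{144}u^{5/6},$$
and $n_3=(1-u)^{-7/6}\le1+\frac52u$ by convexity. Since $\int_0^\infty\mu^{-2/3}(u+\mu)^{-7/3}d\mu=\frac94u^{-2}$, we conclude that
$$\int_\cS\Delta^2n_2\,dm\le\Big(\frac{49}{144}\Big)^2\frac94\int_0^{1/2}u^{-1/3}\Big(1+\frac52u\Big)du=\Big(\frac{49}{64}\Big)^22^{-2/3}<0.37.$$
\end{proof}

\begin{thebibliography}{99}

\bibitem{BZ} A.~M. Balk and V.~E. Zakharov, \emph{Stability of weak-turbulence Kolmogorov spectra}, in Nonlinear Waves and Weak Turbulence, Amer. Math. Soc. Transl. Ser.~2, vol.~182, 1998.

\bibitem{CDG} C.~Collot, H.~Dietert, and P.~Germain, \emph{Stability and cascades for the Kolmogorov--Zakharov spectrum of wave turbulence}, Arch. Ration. Mech. Anal. 248 (2024), Paper No.~7.

\bibitem{CKN} G.~Costa, G.~Krstulovic, and S.~Nazarenko, \emph{Stability of inverse cascade in NLS wave turbulence}, arXiv:2610.19935, 2026.

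\bibitem{DH} Y.~Deng and Z.~Hani, \emph{Full derivation of the wave kinetic equation}, Invent. Math. 233 (2023), 543--724.

\bibitem{DNPZ} S.~Dyachenko, A.~C. Newell, A.~Pushkarev, and V.~E. Zakharov, \emph{Optical turbulence: weak turbulence, condensates and collapsing filaments in the nonlinear Schr\"odinger equation}, Phys. D 57 (1992), 96--160.

\bibitem{EMV1} M.~Escobedo, S.~Mischler, and J.~J.~L. Vel\'azquez, \emph{On the fundamental solution of a linearized Uehling--Uhlenbeck equation}, Arch. Ration. Mech. Anal. 186 (2007), 309--349.

\bibitem{EMV2} M.~Escobedo, S.~Mischler, and J.~J.~L. Vel\'azquez, \emph{Singular solutions for the Uehling--Uhlenbeck equation}, Proc. Roy. Soc. Edinburgh Sect.~A 138 (2008), 67--107.

\bibitem{GIT} P.~Germain, A.~D. Ionescu, and M.-B. Tran, \emph{Optimal local well-posedness theory for the kinetic wave equation}, J. Funct. Anal. 279 (2020), 108570.

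\bibitem{KK} A.~V. Kats and V.~M. Kontorovich, \emph{Symmetry properties of the collision integral and nonisotropic stationary solutions in weak turbulence theory}, Sov. Phys. JETP 37 (1973).

\bibitem{Sz2} G.~Szeg\H o, \emph{On the relative extrema of Legendre polynomials}, Boll. Un. Mat. Ital. (3) 5 (1950), 120--121.

\bibitem{Sz} G.~Szeg\H o, \emph{Orthogonal Polynomials}, 4th ed., American Mathematical Society, 1975.

\bibitem{Wang} J.~Wang, \emph{Global stability of the Kolmogorov--Zakharov spectrum for the wave kinetic equation}, arXiv:2610.34359, 2026.

\bibitem{ZLF} V.~E. Zakharov, V.~S. L'vov, and G.~Falkovich, \emph{Kolmogorov Spectra of Turbulence I: Wave Turbulence}, Springer, 1992.

\bibitem{Zhu} X.~Zhu, \emph{Sharp decay thresholds in weighted $L^\infty$ for wave kinetic equations with power-law dispersion}, arXiv:2607.14892, 2026.

\end{thebibliography}

\end{document}
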